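\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\dbA}{\mathbb{A}}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbP}{\mathbb{P}}
\newcommand{\dbQ}{\mathbb{Q}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Regular and Tame Realizations of Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

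\begin{abstract}
Let $k$ be a field with a procyclic absolute Galois group.
We show that every finite solvable group is the Galois group of a regular extension of $k(t)$, and more generally, that every finite split embedding problem over $k$ with a solvable kernel has a regular solution.
This is the solvable case of the D\`ebes--Deschamps conjecture for these fields.
We also show that a finite solvable group is the Galois group of a tamely ramified regular extension of $\dbF_p(t)$ if and only if it has no quotient of order $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For a field $k$ we write $G_k=\Gal(k^\sep/k)$.
A \textsl{finite embedding problem} over $k$ is a pair of epimorphisms
\[
\gamma\colon G_k\to\Gamma,\qquad \alpha\colon G\to\Gamma,
\]
where $G$ is a finite group.
Its \textsl{kernel} is $N=\Ker(\alpha)$, and it is \textsl{split} if $\alpha$ has a homomorphic section.
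A \textsl{regular solution} is a homomorphism $\psi\colon G_{k(t)}\to G$ such that
\[
\alpha\circ\psi=\gamma\circ\res,\qquad \psi(G_{k^\sep(t)})=N,
\]
where $\res\colon G_{k(t)}\to G_k$ is the restriction map.
When $\Gamma=1$, this amounts to a Galois extension of $k(t)$ with group $G$ in which $k$ is algebraically closed, and one then says that $G$ is \textsl{regular over $k$}.

The regular inverse Galois problem asks whether every finite group is regular over every field.
D\`ebes and Deschamps \cite{DD97} conjectured, more generally, that every finite split embedding problem over every field has a regular solution.
For abelian kernels this is classical \cite[\S16.4]{FJ08}.
For arbitrary kernels it was proved by Pop \cite{Pop96} when $k$ is \textsl{ample}, that is, when every smooth curve over $k$ with a rational point has infinitely many such points.

Koenigsmann conjectured that every infinite field $k$ with $G_k$ finitely generated is ample (\cite{JK10}, see also the survey \cite{BF13}).
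As far as we know, this is open already when $G_k$ is procyclic.
The basic examples are the fixed fields $\overline\dbQ(\sigma)$ of the elements $\sigma\in G_\dbQ$.
By a theorem of Jarden, $\overline\dbQ(\sigma)$ is pseudo algebraically closed, and hence ample, for all $\sigma$ outside a set of measure zero \cite[\S18.6]{FJ08}.
It is also ample when $\sigma$ generates a pro-$\ell$ group \cite[Ch.\ 5]{Jar11}.
Neither result applies to an arbitrary $\sigma$.

Over finite fields there is a further problem, concerning ramification.
Birch \cite{Bir94} asked whether every finite group is the Galois group of a tamely ramified extension of $\dbQ$.
Shafarevich's theorem realizes every finite solvable group over every global field (\cite{Sha54}, \cite[\S9.6]{NSW08}), and over $\dbQ$ the realization can be chosen tame \cite{KM04}.
Over $\dbF_p(t)$ the situation is different.
There the $p$-layers of a solvable group are usually built from wildly ramified Artin--Schreier extensions, whereas in a tame realization they must be unramified everywhere.
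Thus one has to produce unramified $p$-extensions with a prescribed Galois action, without enlarging the constant field.

Here we solve both problems for solvable groups:

\begin{mainthm}
Let $k$ be a field of characteristic $p\geq0$.
\begin{enumerate}
\item[(a)]
Consider a finite embedding problem over $k$ with a solvable kernel $N$.
Suppose that, for every prime $\ell\neq p$ dividing $|N|$, the $\ell$-Sylow subgroups of $G_k$ are trivial or isomorphic to $\dbZ_\ell$.
Then the embedding problem has a regular solution.
\item[(b)]
Suppose that $p>0$.
A finite solvable group is the Galois group of a tamely ramified regular extension of $k(t)$ if and only if it has no quotient of order $p$.
\end{enumerate}
\end{mainthm}

Part (a) gives the D\`ebes--Deschamps conjecture for solvable kernels over all fields with a procyclic absolute Galois group (Corollary \ref{procyclic}).
In particular, every finite solvable group is regular over $\overline\dbQ(\sigma)$ for \textsl{every} $\sigma\in G_\dbQ$.
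This has a consequence for number fields, which does not follow from the statement for almost all $\sigma$ (Corollary \ref{number fields}).
The essential case of (b) is $k=\dbF_p$.
It shows that a solvable group which occurs as the group of a tame cover of the line over $\overline\dbF_p$ already occurs over the prime field.

The proof rests on the shrinking method of Shafarevich, in the form given to it by Schmidt and Wingberg \cite[\S9.6]{NSW08}.
In \S\S\ref{section operator}--\ref{section criterion} we extract from this method a criterion: an $\ell$-group with operators can be realized once the relevant groups $H^1$ are infinite, while the obstructions in $H^2$ lie in a finite set.
Over a global field the obstructions are controlled by duality theorems and by Chebotarev's theorem.
We use instead the freedom to replace $k(t)$ by a larger rational function field.
For $\ell\neq p$ we puncture the line at infinitely many points which remain inert in the Kummer tower $t\mapsto t^\ell$.
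The punctures make $H^1$ infinite, and their contribution to $H^2$ dies in the tower (\S\S\ref{section base change}--\ref{section Kummer}).
For the $p$-layers in (b) no punctures are allowed, and we use the Artin--Schreier tower $t\mapsto t^q-t$.
The action of Frobenius on the geometric Galois group of this tower forces $H^1$ to become infinite and $H^2$ to become finite (\S\ref{section AS}).

\medskip

Several of these tools appear in earlier work.
Serre \cite{Ser90} used Kummer base changes to enlarge $H^1$ in his proof of the solvable case of Abhyankar's conjecture over an algebraically closed field.
Hall \cite{Hal06} and Pollack \cite{Pol08} used such substitutions to keep polynomials over a finite field irreducible.
Pries and Ulmer \cite{PU16} obtained abelian varieties of large rank in Artin--Schreier towers, and \v Cesnavi\v cius \cite{Ces15} deduced the unboundedness of $\ell$-ranks of class groups, for $\ell\neq p$, from the growth of Selmer groups.
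The exactness of compactly supported mod-$p$ cohomology which we use in \S\ref{section AS} is familiar from Crew's treatment of the Deuring--Shafarevich formula \cite{Cre84}.

In other directions, a given finite group is regular over $\dbF_p$ for all sufficiently large $p$ \cite{FV91}, and the regular inverse Galois problem has been solved over certain specially constructed non-ample fields (\cite{Koe04}, \cite{Ye26}).
For realizations over $\dbF_q(t)$ with few, but possibly wild, ramified primes see \cite{BEF23}.

Throughout, homomorphisms and cocycles of profinite groups are continuous, cohomology of schemes is \'etale, and $\Phi(G)$ denotes the Frattini subgroup of $G$.

\section{Free Operator Groups}
\label{section operator}
We fix a prime number $\ell$ and a finite group $Q$.
For $n\geq1$ let $S(n)$ be the free pro-$\ell$ group on the basis $x_{\sigma,i}$, where $\sigma\in Q$ and $1\leq i\leq n$.
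The group $Q$ acts on it by ${}^\tau x_{\sigma,i}=x_{\tau\sigma,i}$.
The lower $\ell$-central series of a pro-$\ell$ group $S$ is given by $S^{(1)}=S$ and $S^{(c+1)}=(S^{(c)})^\ell[S^{(c)},S]$.
We set
\[
F_c(n)=S(n)/S(n)^{(c+1)},\qquad \gr_c(n)=S(n)^{(c)}/S(n)^{(c+1)}.
\]
Thus $\gr_c(n)$ is a finite $\dbF_\ell[Q]$-module, $F_1(n)=\gr_1(n)=\dbF_\ell[Q]^n$, and there is a $Q$-equivariant central extension
\begin{equation}
\label{central extension}
1\to\gr_{c+1}(n)\to F_{c+1}(n)\to F_c(n)\to1.
\end{equation}
Every finite $\ell$-group with a $Q$-action is a $Q$-equivariant quotient of some $F_c(n)$.

Given $r\geq1$, we write the basis of $S(nr)$ as $x_{\sigma,i,j}$, with $1\leq j\leq r$.
For $a=(a_1,\ldots,a_r)\in\dbF_\ell^r$, whose coordinates we represent by $0,1,\ldots,\ell-1$, define a $Q$-equivariant homomorphism
\[
\theta_a\colon S(nr)\to S(n),\qquad x_{\sigma,i,j}\mapsto x_{\sigma,i}^{a_j}.
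\]
It induces maps $F_c(nr)\to F_c(n)$ and $\gr_c(\theta_a)\colon\gr_c(nr)\to\gr_c(n)$.
The following is a version of the shrinking lemma of \cite[\S9.6]{NSW08}.

\begin{lem}
\label{shrinking}
Let $B$ be a finite $\dbF_\ell$-vector space, suppose that $r>c\cdot\dim B$, and let
\[
\beta\colon\Hom_Q(\gr_c(nr),\gr_c(n))\to B
\]
be a linear map.
Then $\beta(\gr_c(\theta_a))=0$ for some $0\neq a\in\dbF_\ell^r$.
\end{lem}
\begin{proof}
The space $\gr_c(nr)$ is spanned by the cosets of the powers $w^{\ell^{c-e}}$, where $1\leq e\leq c$ and $w$ is an iterated commutator of length $e$ in the basis elements \cite[\S3.8]{NSW08}.
Choose a basis among these cosets.
Suppose that the entries of $w$ have third indices $j_1,\ldots,j_e$, and let $w'\in S(n)$ be obtained from $w$ by deleting these indices.
Then $\gr_c(\theta_a)$ maps the coset of $w^{\ell^{c-e}}$ to $a_{j_1}\cdots a_{j_e}$ times the coset of $(w')^{\ell^{c-e}}$.
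Hence the matrix entries of $\gr_c(\theta_a)$ are polynomials in $a$ of degree $\leq c$ with no constant term.

After extending $\beta$ linearly to all $\dbF_\ell$-linear maps $\gr_c(nr)\to\gr_c(n)$, we see that the same holds for the coordinates of $\beta(\gr_c(\theta_a))$.
By the Chevalley--Warning theorem, they have a common zero $a\neq0$.
\end{proof}

\section{A Cohomological Criterion}
\label{section criterion}
Let $\ell$ and $Q$ be as before.
We consider the following data:
\begin{itemize}
\item
a sequence of epimorphisms of profinite groups $\Pi_0\leftarrow\Pi_1\leftarrow\Pi_2\leftarrow\cdots$;
\item
closed normal subgroups $\overline\Pi_j$ of $\Pi_j$, such that $\overline\Pi_{j+1}$ is mapped onto $\overline\Pi_j$;
\item
elements $\delta_j\in\Pi_j$, such that $\delta_{j+1}$ is mapped to $\delta_j$;
\item
an epimorphism $\rho\colon\Pi_0\to Q$ with $\rho(\delta_0)=1$.
\end{itemize}
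We also write $\rho$ for the induced maps $\Pi_j\to Q$, and set $\Omega_j=\overline\Pi_j\cap\Ker(\rho)$.
Then $\Omega_{j+1}$ is mapped onto $\Omega_j$.

When $Q$ acts on a finite group $N$, a $1$-cocycle $z\colon\Pi_j\to N$ is the same as a homomorphism $(z,\rho)\colon\Pi_j\to N\rtimes Q$.
If $N$ is abelian, then $z|_{\Omega_j}$ is a $\Pi_j$-equivariant homomorphism, so $z(\Omega_j)$ is a $Q$-submodule of $N$.

\begin{prop}
\label{criterion}
Let $N$ be a finite $\ell$-group with a $Q$-action.
Assume that:
\begin{enumerate}
\item[(1)]
For every finite $\dbF_\ell[Q]$-module $M$ and every $j\geq0$, the inflation map $H^2(\Pi_j,M)\to H^2(\Pi_{j+1},M)$ has a finite image.
\item[(2)]
For every simple quotient $M$ of the $\dbF_\ell[Q]$-module $N/\Phi(N)$, the restriction map $H^1(\Pi_0,M)\to H^1(\overline\Pi_0,M)$ has an infinite image.
\end{enumerate}
Then for some $j$ there is a $1$-cocycle $z\colon\Pi_j\to N$ with $z(\Omega_j)=N$ and $z(\delta_j)=1$.
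\end{prop}
\begin{proof}
Let $T$ be the maximal semisimple quotient of $N/\Phi(N)$.
We first show that for every $m$ there is a $1$-cocycle $y\colon\Pi_0\to T^m$ with $y(\Omega_0)=T^m$.

We add one simple summand at a time.
Let $y\colon\Pi_0\to T'$ be a $1$-cocycle into a finite module with $y(\Omega_0)=T'$, and let $M$ be a simple summand of $T$.
As $\Omega_0$ is open in $\overline\Pi_0$, the map $H^1(\overline\Pi_0,M)\to\Hom(\Omega_0,M)$ has a finite kernel.
By (2), the $1$-cocycles $y'\colon\Pi_0\to M$ therefore have infinitely many restrictions to $\Omega_0$.
We choose $y'$ such that $y'|_{\Omega_0}$ does not factor through $y|_{\Omega_0}$.
Then $(y,y')(\Omega_0)$ is a submodule of $T'\oplus M$ which projects onto $T'$ and intersects $M$ nontrivially.
It is therefore $T'\oplus M$, as required.

Next we fix a $Q$-equivariant epimorphism $F_{c_0}(n)\to N$.
It induces an epimorphism $F_1(n)\to T$, and thus, for all $c,m\geq1$, an epimorphism
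\[
\epsilon\colon F_c(nm)\to F_1(nm)=F_1(n)^m\to T^m.
\]
Call a $1$-cocycle $z\colon\Pi_j\to F_c(nm)$ \textsl{full} if $\epsilon(z(\Omega_j))=T^m$.
The map $\theta_a\colon S(nmr)\to S(nm)$ induces the map $(T^m)^r\to T^m$, $(u_i)\mapsto\sum a_iu_i$.
Hence composition with $\theta_a$ preserves fullness when $a\neq0$.
We prove the following statements by induction on $c\geq1$:
\begin{enumerate}
\item[$(A_c)$]
For every $m$ there is a full $z\colon\Pi_c\to F_c(nm)$ with $z(\delta_c)\in\gr_c(nm)$.
\item[$(B_c)$]
For every $m$ there is a full $z\colon\Pi_c\to F_c(nm)$ with $z(\delta_c)=1$.
\end{enumerate}

For $(A_1)$, let $R$ be the kernel of $F_1(nm)\to T^m$.
Take $r$ larger than the dimension of the image of $H^2(\Pi_0,R)$ in $H^2(\Pi_1,R)$.
Choose a $1$-cocycle $(y_1,\ldots,y_r)\colon\Pi_0\to(T^m)^r$ which is surjective on $\Omega_0$.
Then some nontrivial linear combination $y=\sum a_iy_i$ has trivial image in $H^2(\Pi_1,R)$ under the connecting homomorphism.
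It lifts to a $1$-cocycle $\Pi_1\to F_1(nm)$, which is full.

Assume $(A_c)$.
Take $r>c\cdot\dim\gr_c(nm)$ and a full $z\colon\Pi_c\to F_c(nmr)$ with $z(\delta_c)\in\gr_c(nmr)$.
Lemma \ref{shrinking}, applied to $\beta(f)=f(z(\delta_c))$, gives $a\neq0$ such that $\theta_a(z(\delta_c))=1$.
This proves $(B_c)$.

Assume $(B_c)$, and let $B$ be the image of
\[
H^2(\Pi_c,\gr_{c+1}(nm))\to H^2(\Pi_{c+1},\gr_{c+1}(nm)).
\]
It is finite by (1).
Take $r>(c+1)\dim B$ and a full $z\colon\Pi_c\to F_c(nmr)$ with $z(\delta_c)=1$.
Let $o(z)\in H^2(\Pi_c,\gr_{c+1}(nmr))$ be the obstruction to lifting $z$ along (\ref{central extension}).
By naturality, $o(\theta_a\circ z)=\gr_{c+1}(\theta_a)_*o(z)$.
We apply Lemma \ref{shrinking} in degree $c+1$, where $\beta(f)\in B$ is the inflation of $f_*o(z)$.
This gives $a\neq0$ such that $\theta_a\circ z$ lifts to a $1$-cocycle $\Pi_{c+1}\to F_{c+1}(nm)$.
The lift is full and maps $\delta_{c+1}$ into $\gr_{c+1}(nm)$, which proves $(A_{c+1})$.

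Finally, take the $1$-cocycle given by $(B_{c_0})$ for $m=1$, and let $z$ be its composition with $F_{c_0}(n)\to N$.
The image of $z(\Omega_{c_0})$ in $N/\Phi(N)$ is a submodule which projects onto $T$.
By Nakayama's lemma it is all of $N/\Phi(N)$, so $z(\Omega_{c_0})=N$.
\end{proof}

\section{Polynomial Base Changes}
\label{section base change}
In \S\S\ref{section base change}--\ref{section AS}, $k$ is a perfect field of characteristic $p\geq0$ with algebraic closure $\bar k$.
For a $k$-scheme $Y$ we write $\overline Y=Y\times_k\bar k$.

By a \textsl{cover} we mean an epimorphism $\rho\colon G_{k(t)}\to Q$ onto a finite group which is unramified at $\infty$.
Its \textsl{geometric image} is $\rho(G_{\bar k(t)})$.
We say that $\rho$ \textsl{splits at $\infty$} if it is trivial on the decomposition groups at $\infty$.

Let $g$ be a polynomial over $k$ with $g'\neq0$.
Setting $t=g(s)$ we obtain a separable extension $k(s)/k(t)$ which is totally ramified at $\infty$.
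It is therefore linearly disjoint from every Galois extension of $k(t)$ which is unramified at $\infty$, and likewise over $\bar k$.
Hence, for every open set $\infty\in U\subseteq\dbP^1_k$, the maps
\begin{equation}
\label{surjectivity}
\pi_1(g^{-1}(U))\to\pi_1(U),\qquad \pi_1(\overline{g^{-1}(U)})\to\pi_1(\overline U)
\end{equation}
are surjective.
Restricting a cover $\rho$ to $G_{k(s)}$ and renaming the variable, we thus obtain a cover $g^*\rho$ with the same group and the same geometric image.
If $\rho$ is tame, or splits at $\infty$, then the same holds for $g^*\rho$.

We take $\infty$ as the base point of all fundamental groups.
When $k$ is finite, this rational point gives a Frobenius element in $\pi_1(U)$.
Since $g(\infty)=\infty$, these elements are compatible with (\ref{surjectivity}).

\begin{defin}
Let $\rho\colon G_{k(t)}\to Q$ be a cover, and let $Q$ act on a finite group $N$.
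An \textsl{$N$-enlargement} of $\rho$ is a cover $\psi\colon G_{k(t)}\to N\rtimes Q$ whose geometric image contains $N$, and which lifts $g^*\rho$ for some polynomial $g$ as above.
\end{defin}

We will need a supply of closed points $P$ of $\dbA^1_k$.
We denote the residue field of $P$ by $\kappa(P)$.
For a prime $\ell\neq p$ let $\mu=\mu_\ell$ if $\ell$ is odd, and $\mu=\mu_4$ if $\ell=2$.

\begin{lem}
\label{points}
Let $L/k(t)$ be a finite Galois extension which is unramified at $\infty$, and let $\ell\neq p$ be a prime.
There are infinitely many closed points $P$ of $\dbA^1_k$ such that:
\begin{enumerate}
\item[(i)]
$P$ splits completely in $L$, and $\mu\subseteq\kappa(P)$;
\item[(ii)]
either the order of $G_{\kappa(P)}$ is prime to $\ell$, or $t(P)$ is not an $\ell$th power in $\kappa(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $k$ is finite.
The field $L(\mu,t^{1/\ell})$ is Galois over $k(t)$, and it differs from $L(\mu)$, since it is ramified at $\infty$.
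We apply Chebotarev's theorem to a nontrivial element of $\Gal(L(\mu,t^{1/\ell})/L(\mu))$.

Now let $k$ be infinite.
Let $T$ be a finite set of closed points of $\dbP^1_k$ which contains $0,\infty$ and the branch points of $L$.
It suffices to find one point $P\notin T$ satisfying (i) and (ii).

Take a finite extension $k_1$ of $k$ which contains $\mu$ and the residue fields of $L$ above $\infty$.
If $\ell$ divides the order of $G_{k_1}$, then after enlarging $k_1$ we may assume that it has a cyclic extension of degree $\ell$, and we choose $b\in k_1^\times\setminus(k_1^\times)^\ell$.
Otherwise we set $b=1$.
Let $X$ be the smooth projective curve over $k_1$ with function field $Lk_1$.
It is geometrically connected, and has a $k_1$-rational point $x_0$ at which $t$ has a simple pole.
Let $D$ be the reduced preimage of $T$ in $X$, choose a closed point $z\notin D$, and let $n$ be a large multiple of $\ell$.
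Consider
\[
V=\bigl\{f\in H^0(X,\calO(nz))\ \bigm|\ f(x_0)=b,\ \ f=1\hbox{ on }D\setminus\{x_0\}\bigr\}
\]
as an affine space over $k$.
Its $\bar k$-points are sections of $\calO(nz)$ on the curve $\overline X=X\times_k\bar k$, which need not be connected.

By Riemann--Roch, for every effective divisor $E$ on $\overline X$ of degree $\leq2$ which is disjoint from $\overline D$, the sections in $V$ which vanish on $E$ form an affine subspace of codimension $\deg E$.
We apply this to the finitely many points above $z$, and to the one-dimensional family of divisors $x+x'$ with $t(x)=t(x')$, where possibly $x=x'$.
The union of the resulting subspaces is not dense in $V$.
As $k$ is infinite, there is a $k$-point $f$ of $V$ outside this union.
Then
\[
\mathrm{div}(f)=x_1+\cdots+x_e-nz,
\]
where $x_1,\ldots,x_e$ are distinct closed points outside $D\cup\{z\}$, and $t$ is injective on the set of zeros of $f$ in $\overline X$.

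Let $P_i\notin T$ be the image of $x_i$ in $\dbP^1_k$.
The injectivity implies that $\kappa(P_i)=\kappa(x_i)\supseteq k_1$.
Since $L/k(t)$ is Galois and unramified at $P_i$, this gives (i).
If the order of $G_{k_1}$ is prime to $\ell$, then (ii) holds as well.
Otherwise we use Weil reciprocity:
\[
N_{\kappa(z)/k_1}(t(z))^{-n}\prod_{i=1}^eN_{\kappa(x_i)/k_1}(t(x_i))=f(\mathrm{div}(t))=b^{-1}.
\]
As $\ell$ divides $n$, some $t(x_i)$ is not an $\ell$th power in $\kappa(x_i)$.
\end{proof}

\section{The Kummer Tower}
\label{section Kummer}

\begin{prop}
\label{Kummer}
Let $\ell\neq p$ be a prime such that the $\ell$-Sylow subgroups of $G_k$ are trivial or isomorphic to $\dbZ_\ell$.
Let $\rho\colon G_{k(t)}\to Q$ be a cover, and let $Q$ act on a finite $\ell$-group $N$.
Then $\rho$ has an $N$-enlargement.
If $k$ is finite and $\rho$ splits at $\infty$, then the enlargement can be chosen to split at $\infty$.
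\end{prop}
\begin{proof}
Let $L$ be the fixed field of $\Ker(\rho)$, and let $U\subseteq\dbP^1_k$ be the complement of its branch locus.
Choose an infinite set $\Sigma$ of points $P\neq0$ as in Lemma \ref{points}.
Let $U_j$ and $\Sigma_j$ be the preimages of $U$ and $\Sigma$ under $t\mapsto t^{\ell^j}$.
Let $Y_j=U_j\setminus\Sigma_j$, that is, the inverse limit of the curves obtained from $U_j$ by removing finitely many points of $\Sigma_j$.
We set
\[
\Pi_j=\pi_1(Y_j),\qquad\overline\Pi_j=\pi_1(\overline Y_j).
\]
If $k$ is finite and $\rho$ splits at $\infty$, let $\delta_j$ be the Frobenius element at $\infty$, and otherwise let $\delta_j=1$.
In view of (\ref{surjectivity}), we are in the setting of \S\ref{section criterion}.
For a $1$-cocycle $z$ as in Proposition \ref{criterion}, the homomorphism $(z,\rho)$ is the required enlargement.
So we only have to verify conditions (1) and (2).

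Let $M$ be a finite $\dbF_\ell[Q]$-module, viewed as a locally constant sheaf on $U_j$.
The groups $H^b(\overline U_j,M)$ are finite.
The groups $H^a(G_k,H^b(\overline U_j,M))$ embed in the corresponding cohomology groups of an $\ell$-Sylow subgroup, so they are finite as well.
By the Hochschild--Serre spectral sequence, $H^2(U_j,M)$ is finite.
Localization and purity give an exact sequence
\begin{equation}
\label{localization}
\begin{split}
H^1(Y_j,M)&\to\bigoplus_{P\in\Sigma_j}H^0(\kappa(P),M(-1))\to H^2(U_j,M)\\
&\to H^2(Y_j,M)\to\bigoplus_{P\in\Sigma_j}H^1(\kappa(P),M(-1)).
\end{split}
\end{equation}
By Lemma \ref{points}(i), $G_{\kappa(P)}$ acts trivially on $M(-1)$ for every $P\in\Sigma_j$.

We claim that, for $P'\in\Sigma_{j+1}$ above $P\in\Sigma_j$, the restriction map
\[
H^1(\kappa(P),\dbF_\ell)\to H^1(\kappa(P'),\dbF_\ell)
\]
is zero.
Let $P_0\in\Sigma$ be the point below $P$.
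If the order of $G_{\kappa(P_0)}$ is prime to $\ell$, then both groups vanish.
Otherwise $t(P_0)$ is not an $\ell$th power.
Since $\mu\subseteq\kappa(P_0)$, all the polynomials $Z^{\ell^i}-t(P_0)$ are then irreducible over $\kappa(P_0)$, and $\kappa(P')/\kappa(P)$ is cyclic of degree $\ell$.
The $\ell$-Sylow subgroups of $G_{\kappa(P)}$ are procyclic, so $\dim H^1(\kappa(P),\dbF_\ell)\leq1$.
This space is therefore spanned by a character of $\Gal(\kappa(P')/\kappa(P))$, and the claim follows.

The map $U_{j+1}\to U_j$ is \'etale at the points of $\Sigma_{j+1}$, so it acts on the last term of (\ref{localization}) by restriction, and hence by zero.
Thus the image of $H^2(Y_j,M)$ in $H^2(Y_{j+1},M)$ is contained in the image of the finite group $H^2(U_{j+1},M)$.
Since $H^2(\Pi_{j+1},M)$ embeds naturally in $H^2(Y_{j+1},M)$, this gives (1).

For (2), let $M\neq0$ and take $j=0$ in (\ref{localization}).
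The second term is infinite and the third is finite.
So the first map has an infinite image.
The residues of a class in $H^1(Y_0,M)=H^1(\Pi_0,M)$ are determined by its restrictions to the inertia groups, which are contained in $\overline\Pi_0$.
Consequently, $H^1(\Pi_0,M)$ has an infinite image in $H^1(\overline\Pi_0,M)$.
\end{proof}

\section{The Artin--Schreier Tower}
\label{section AS}
In this section $p>0$, and we consider $p$-groups.
If wild ramification is allowed, no base change is needed:

\begin{prop}
\label{wild}
Let $\rho\colon G_{k(t)}\to Q$ be a cover, and let $Q$ act on a finite $p$-group $N$.
Then $\rho$ has an $N$-enlargement.
\end{prop}
\begin{proof}
Let $Y$ be the spectrum of the local ring of $\dbP^1_k$ at $\infty$.
We apply Proposition \ref{criterion} to the constant sequence $\Pi_j=\pi_1(Y)$, with $\overline\Pi_j=\pi_1(\overline Y)$ and $\delta_j=1$.
As $Y$ is affine of characteristic $p$, its $p$-cohomological dimension is $\leq1$ \cite[Exp.\ X, Th.\ 5.1]{SGA4}.
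This gives (1).

Let $M$ be a simple $\dbF_p[Q]$-module, and fix an epimorphism $\dbF_p[Q]\to M$.
Let $L$ be the fixed field of $\Ker(\rho)$, and let $P\neq\infty$ split completely in $L$.
Choose $f\in L$ which has a simple pole at one point above $P$, and is regular at the other points above $P$ and at the points above $\infty$.
By Shapiro's lemma, the Artin--Schreier class of $f$ gives an element of $H^1(Y,\dbF_p[Q])$.
It maps an inertia group at $P$ onto a line $\dbF_p\sigma$, with $\sigma\in Q$.
Since $\sigma$ generates $\dbF_p[Q]$, the image of this element in $H^1(Y,M)$ is ramified at $P$.
There are infinitely many such points $P$ (Lemma \ref{points}), and each class in $H^1(\overline Y,M)$ is ramified at only finitely many points.
This gives (2).
\end{proof}

The rest of the section is devoted to the unramified version.

\begin{thm}
\label{unramified}
Let $k=\dbF_q$, where $q=p^\nu$, and let $\rho\colon G_{k(t)}\to Q$ be a tame cover which splits at $\infty$.
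Let $Q$ act on a finite $p$-group $N$ with $N=[N,Q]$.
Then $\rho$ has an $N$-enlargement which splits at $\infty$, and whose inertia groups intersect $N$ trivially.
In particular, this enlargement is tame.
\end{thm}

Let $g_j$ be the $j$th iterate of the polynomial $t^q-t$.
Let $L_j/k(t)$ be the extension defined by $g_j^*\rho$, and $X_j$ its smooth projective curve.
As $\infty$ splits in $L_j$, the geometric image of $g_j^*\rho$ is $Q$.
Let $L_j^{\mathrm{ur}}$ be the maximal unramified extension of $L_j$, and set
\[
\Pi_j=\Gal(L_j^{\mathrm{ur}}/k(t)),\qquad\overline\Pi_j=\Gal(L_j^{\mathrm{ur}}/\bar k(t)).
\]
By (\ref{surjectivity}), these groups form inverse systems with surjective transition maps.
We denote their limits by $\Pi$ and $\overline\Pi$.

Let $\varphi\in G_k$ be the automorphism $x\mapsto x^q$.
Fix a finite $\dbF_p[Q]$-module $M$.
It defines a locally constant sheaf on the complement $U_j$ of the branch locus of $L_j$.
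Let $\calM_j$ be the direct image of this sheaf on $\dbP^1_k$.
We will use the fact that a curve over $\bar k$ has $p$-cohomological dimension $\leq1$ \cite[Exp.\ X, Cor.\ 5.2]{SGA4}.

\begin{lem}
\label{comparison}
\begin{enumerate}
\item[(a)]
$H^1(\overline\Pi_j,M)=H^1(\dbP^1_{\bar k},\calM_j)$.
\item[(b)]
The map $H^1(\Pi_j,M)\to H^1(\overline\Pi_j,M)^\varphi$ is surjective, and $H^2(\Pi_j,M)$ is naturally isomorphic to the cokernel of $\varphi-1$ on $H^1(\overline\Pi_j,M)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a)\quad
Both groups are subgroups of $H^1(\overline U_j,M)$.
The second consists of the classes which vanish on every inertia group $I$, and the first of the classes which vanish on every $I\cap\Ker(g_j^*\rho)$.
By tameness, the latter subgroup has index prime to $p$ in $I$, so the two conditions are equivalent.

\medskip

(b)\quad
Again by tameness, a $p$-Sylow subgroup $Q_p$ of $Q$ acts freely on $\overline X_j$.
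Its preimage in $\overline\Pi_j$ is therefore $\pi_1(\overline X_j/Q_p)$.
Now $H^2(\pi_1(\overline X_j/Q_p),M)$ embeds in $H^2(\overline X_j/Q_p,M)=0$.
Since $[Q:Q_p]$ is prime to $p$, also $H^2(\overline\Pi_j,M)=0$.
Both assertions now follow from the Hochschild--Serre spectral sequence for $\Pi_j/\overline\Pi_j\cong\hat\dbZ$.
\end{proof}

The map $g_j\colon\dbA^1\to\dbA^1$ is finite \'etale.
Over $\bar k$ it is Galois, and its group consists of the translations by the elements of
\[
A_j=\Ker\bigl((\varphi-1)^j\colon\bar k\to\bar k\bigr).
\]
Here $\dim_{\dbF_q}A_j=j$, and the kernel of $\varphi-1$ is one-dimensional.
So $A_j$ is a cyclic $\dbF_q[\varphi]$-module.
The transition maps $\varphi-1\colon A_{j+1}\to A_j$ are surjective, whence
\begin{equation}
\label{structure of A}
A:=\varprojlim A_j\cong\dbF_q[[\varphi-1]]\cong\dbF_q[[\dbZ_p]],
\end{equation}
where $G_k=\hat\dbZ$ acts by multiplication through its quotient $\dbZ_p$.

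The tower makes $A\rtimes G_k$ a quotient of $\pi_1(\dbA^1_k)$.
A finite discrete $\dbF_p[A\rtimes G_k]$-module $R$ thus defines a locally constant sheaf on $\dbA^1_k$, and we obtain a finite $G_k$-module
\[
W(R)=H^1_c(\dbA^1_{\bar k},\calM_0\otimes R).
\]
The corresponding group $H^0_c$ vanishes, since $\calM_0\otimes R$ has no nonzero sections with finite support, and $H^2_c$ vanishes by the bound on the cohomological dimension.
Hence \textsl{the functor $W$ is exact}.
We extend it to all discrete modules by direct limits.
If $A$ acts trivially on $R$, then
\begin{equation}
\label{constant R}
W(R)=W(\dbF_p)\otimes R.
\end{equation}

Let $C_j$ be the module of all functions $A_j\to\dbF_p$, and let $C=\varinjlim C_j$.
The sheaf defined by $C_j$ is $g_{j*}\dbF_p$.
As $g_j$ is \'etale on $\dbA^1$, we have there $g_j^*\calM_0=\calM_j$.
The projection formula gives $W(C_j)=H^1_c(\dbA^1_{\bar k},\calM_j)$.
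The stalk of $\calM_j$ at $\infty$ is $M$, with the trivial action of $\varphi$.
Using Lemma \ref{comparison}(a), we obtain exact sequences of $G_k$-modules
\begin{equation}
\label{compact support}
0\to M/M^Q\to W(C_j)\to H^1(\overline\Pi_j,M)\to0,
\end{equation}
which are compatible with the transition maps.

Finally, let $A^\vee=\Hom(A,\dbF_p)\subseteq C$.
Let $C^{\leq d}$ be the span of the products of at most $d$ elements of $A^\vee$.
Every function on a finite $\dbF_p$-vector space is a polynomial, so these submodules exhaust $C$.
One has $C^{\leq0}=\dbF_p$.
For $d\geq1$, the group $A$ acts trivially on $C^{\leq d}/C^{\leq d-1}$, and this $G_k$-module is a quotient of $(A^\vee)^{\otimes d}$.

\begin{prop}
\label{H2 finite}
The group $H^2(\Pi,M)$ is finite.
\end{prop}
\begin{proof}
Let $B$ be any discrete $\dbF_p[G_k]$-module.
By (\ref{structure of A}), $B\otimes A^\vee$ is a direct sum of $\nu$ copies of the module coinduced from the restriction of $B$ to $\Ker(\hat\dbZ\to\dbZ_p)$.
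This kernel has order prime to $p$, so Shapiro's lemma gives $H^1(G_k,B\otimes A^\vee)=0$.
In other words, $\varphi-1$ is surjective on $B\otimes A^\vee$, and therefore on all its quotients.

Taking $B=W(\dbF_p)\otimes(A^\vee)^{\otimes(d-1)}$ and using (\ref{constant R}), we see that $\varphi-1$ is surjective on $W(C^{\leq d}/C^{\leq d-1})$ for every $d\geq1$.
By the exactness of $W$ and induction on $d$,
\[
W(C)=W(\dbF_p)+(\varphi-1)W(C).
\]
Thus the cokernel of $\varphi-1$ on $W(C)$ is finite.
By (\ref{compact support}) and Lemma \ref{comparison}(b), $H^2(\Pi,M)=\varinjlim H^2(\Pi_j,M)$ is a quotient of this cokernel.
\end{proof}

\begin{prop}
\label{H1 infinite}
If $M\neq M^Q$, then $H^1(\Pi,M)\to H^1(\overline\Pi,M)$ has an infinite image.
\end{prop}
\begin{proof}
Let $E$ be the generalized eigenspace of $\varphi$ on $W(\dbF_p)$ for the eigenvalue $1$.
By (\ref{compact support}) for $j=0$, we have $E\neq0$.
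Let $j\geq\dim E$ be a power of $p$.
Then $\varphi^j-1=(\varphi-1)^j$ annihilates both $E$ and $A_j$.

Since $\dim_{\dbF_p}A_j=\nu j$, every function on $A_j$ is a polynomial of degree $\leq(p-1)\nu j$.
So the degree filtration of $C_j$ has at most $p\nu j$ nonzero quotients $R$.
Both $A$ and $\varphi^j$ act trivially on each of them.
It follows from (\ref{constant R}) that the generalized $1$-eigenspace of $\varphi$ on $W(R)$ is $E\otimes R$, and that it is annihilated by $(\varphi-1)^j$.

By exactness, the generalized $1$-eigenspace of $\varphi$ on $W(C_j)$ has dimension $q^j\dim E$, and is annihilated by $(\varphi-1)^{p\nu j^2}$.
Counting Jordan blocks and using (\ref{compact support}), we get
\[
\dim H^1(\overline\Pi_j,M)^\varphi\ \geq\ \dim W(C_j)^\varphi-\dim M\ \geq\ \frac{q^j}{p\nu j^2}-\dim M.
\]
The right-hand side is unbounded.
By Lemma \ref{comparison}(b), these invariant classes come from $H^1(\Pi_j,M)$.
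It remains to note that the inflation $H^1(\overline\Pi_j,M)\to H^1(\overline\Pi,M)$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unramified}]
We apply Proposition \ref{criterion} to the constant sequence formed by $\Pi$, $\overline\Pi$, and the Frobenius element at $\infty$.
Condition (1) holds by Proposition \ref{H2 finite}.
Since $N=[N,Q]$, the group $Q$ acts nontrivially on every simple quotient of $N/\Phi(N)$, so (2) holds by Proposition \ref{H1 infinite}.
The resulting homomorphism $\Pi\to N\rtimes Q$ factors through some $\Pi_j$.
It is then an $N$-enlargement lifting $g_j^*\rho$, it splits at $\infty$, and the corresponding field is unramified over $L_j$.
\end{proof}

\begin{exam}
Let $p$ be odd, and let $\rho$ be given by $y^2=t(t+1)$.
Every finite $p$-group is a quotient of a finite $p$-group with an involution which inverts a set of generators.
Hence every finite $p$-group is, for some $j$, the Galois group of a geometrically connected \'etale cover of the smooth projective curve $y^2=g_j(t)(g_j(t)+1)$ over $\dbF_q$, in which both points at infinity split completely.
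\end{exam}

\section{Proof of the Main Theorem}
\label{section proof}
The passage to solvable groups uses the following standard fact.

\begin{lem}
\label{supplement}
Let $N$ be a solvable normal subgroup of a finite group $G$ with $N\not\leq\Phi(G)$.
Then there are a normal subgroup $F\leq N$ of $G$ of prime power order, and a proper subgroup $H$ of $G$, such that $G=FH$.
\end{lem}
\begin{proof}
Let $N_0=N\cap\Phi(G)$, and let $R/N_0$ be a minimal normal subgroup of $G/N_0$ contained in $N/N_0$.
It is an $\ell$-group for some prime $\ell$.
For an $\ell$-Sylow subgroup $F$ of $R$ we have $R=FN_0$.
The Frattini argument gives $G=N_G(F)R=N_G(F)\Phi(G)$, so $F$ is normal in $G$.
As $F\not\leq\Phi(G)$, some maximal subgroup $H$ of $G$ does not contain $F$.
\end{proof}

When $F$ is normal in $G=FH$, we let $H$ act on $F$ by conjugation.
Multiplication is then an epimorphism $F\rtimes H\to G$.

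\begin{proof}[Proof of the Main Theorem]
(a)\quad
Replacing $k$ by its perfect closure does not change the groups $G_k$, $G_{k(t)}$ and $G_{k^\sep(t)}$.
So we may assume that $k$ is perfect.
We show by induction on $|G|$ that there is a regular solution which is unramified at $\infty$.
Note that such solutions are covers, and remain regular solutions after a polynomial base change.

Suppose first that $N\leq\Phi(G)$.
Then $N$ is nilpotent, so it is the direct product of its Sylow subgroups $N_1,\ldots,N_r$.
For every prime $\ell$ dividing $|N|$ one has $\mathrm{cd}_\ell(G_k)\leq1$.
Indeed, this holds by assumption for $\ell\neq p$, and by Artin--Schreier theory for $\ell=p$.
Hence $\gamma$ lifts to a homomorphism $\gamma'\colon G_k\to G$.
Let $Q_0$ be its image, and set
\[
Q_i=(N_1\times\cdots\times N_i)\rtimes Q_0=N_i\rtimes Q_{i-1}.
\]
We start with the cover $\gamma'\circ\res\colon G_{k(t)}\to Q_0$, and successively take $N_i$-enlargements, using Propositions \ref{Kummer} and \ref{wild}.
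This gives a cover with group $N\rtimes Q_0$ and geometric image $N$, which lifts $\gamma'\circ\res$.
Its composition with $N\rtimes Q_0\to G$ is the desired solution.

If $N\not\leq\Phi(G)$, take $F$ and $H$ as in Lemma \ref{supplement}.
Then $\alpha|_H\colon H\to\Gamma$ is surjective with kernel $H\cap N$.
By induction, this embedding problem has a regular solution $\rho\colon G_{k(t)}\to H$ which is unramified at $\infty$.
By Proposition \ref{Kummer} or \ref{wild}, $\rho$ has an $F$-enlargement.
Its composition with $F\rtimes H\to G$ lifts $\gamma\circ\res$, and has geometric image $F(H\cap N)=N$.

\medskip

(b)\quad
A tame Galois extension of $k(t)$ of degree $p$ is unramified everywhere, so it is not regular.
This proves the necessity of the condition.

For the converse we may take $k=\dbF_p$, since regularity and tameness are preserved by extension of constants.
Let $G$ be solvable with no quotient of order $p$.
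We show by induction on $|G|$ that there is a tame cover $G_{k(t)}\to G$ which splits at $\infty$.
Such a cover is necessarily regular.

The case $G=1$ is clear.
For $G\neq1$ we apply Lemma \ref{supplement} with $N=G$, and write $G=FH$, where $F$ is a normal $\ell$-subgroup and $H\neq G$.
We take $H$ minimal subject to $G=FH$.
Then $H$ has no normal subgroup $H_0$ of index $p$.
Indeed, $FH_0$ would be a normal subgroup of $G$ of index dividing $p$, so $FH_0=G$, contrary to the minimality.
By induction there is a tame cover $\rho\colon G_{k(t)}\to H$ which splits at $\infty$.

If $\ell\neq p$, then Proposition \ref{Kummer} gives an $F$-enlargement of $\rho$ which splits at $\infty$.
Its inertia groups have order prime to $p$, so it is tame.
We compose it with $F\rtimes H\to G$.

If $\ell=p$, we choose a normal subgroup $F'\leq F$ of $G$ which is minimal subject to $G=F'H$.
The subgroups $[F',H]$ and $[F',H]H$ are normalized by $F'$ and by $H$, so they are normal in $G$.
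The quotient $G/[F',H]H$ is a $p$-group, and is therefore trivial.
By the minimality, $F'=[F',H]$.
Theorem \ref{unramified} now gives a tame $F'$-enlargement of $\rho$ which splits at $\infty$, and we compose it with $F'\rtimes H\to G$.
\end{proof}

\begin{cor}
\label{procyclic}
If $G_k$ is procyclic, then every finite split embedding problem over $k$ with a solvable kernel has a regular solution.
In particular, every finite solvable group is regular over $k$.
\end{cor}
\begin{proof}
If $G_k$ is torsion-free, apply part (a) of the Main Theorem.
Otherwise $G_k$ contains an involution, by the Artin--Schreier theorem.
An involution in an absolute Galois group generates its own centralizer, so $k$ is real closed.
It is then ample, and Pop's theorem \cite{Pop96} applies.
\end{proof}

\begin{cor}
\label{number fields}
For every finite solvable group $G$ there is a finite Galois extension $E/\dbQ$ such that $G$ is regular over the fixed field of every cyclic subgroup of $\Gal(E/\dbQ)$.
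\end{cor}
\begin{proof}
For $\sigma\in G_\dbQ$, a regular realization of $G$ over $\overline\dbQ(\sigma)$ is defined over a number field $k_\sigma$ which is fixed by $\sigma$.
The open subgroups $G_{k_\sigma}$ cover $G_\dbQ$, so finitely many of them do.
Take $E$ containing the corresponding fields $k_\sigma$.
Then every element of $\Gal(E/\dbQ)$ fixes one of these fields.
\end{proof}

\begin{rem}
Our argument does not show that infinite fields with a procyclic absolute Galois group are ample, and it does not cover all fields with $G_k$ finitely generated.
For the latter fields the groups $H^2(U_j,M)$ in (\ref{localization}) are still finite.
However $H^1(\kappa(P),\dbF_\ell)$ may have dimension $>1$, and then it does not die in a cyclic extension of degree $\ell$.
\end{rem}

\end{document}
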